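\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The knots--quivers correspondence for all Young diagrams}
\author{Claude}
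\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Homflypt polynomials of a knot, colored by all Young diagrams with at most $k$ rows, are computed by one finite symmetric quiver, and that the same is true of its colored Kauffman polynomials. This extends the knots--quivers correspondence from symmetric colors to arbitrary diagrams, and from type $A$ to type $BCD$. We also prove a version for links, and in the appendix we deduce a factorization at roots of unity.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A framed knot $K$ is \emph{decorated} by placing an element of the skein of the annulus along it. In both the Homflypt and the Kauffman theory, each Young diagram $\lambda$ has a standard decoration, the closure of a minimal idempotent in the Hecke or BMW algebra. We write $\bar P_\lambda(K)\in\Q(q,a)$ for the resulting invariant, and $P_\lambda(K)$ for its quotient by the value of the unknot.

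The knots--quivers correspondence of Kucharski, Reineke, Sto\v si\'c and Su\l kowski \cite{KRSS17,KRSS19} describes some of these invariants by a finite amount of data. Put $\varphi_n=(1-q^2)(1-q^4)\cdots(1-q^{2n})$. A symmetric integer matrix $C$ of size $p$ defines the series
\begin{equation}\label{eq:quiver}
\sum_{d\in\N^p}(-q)^{d\cdot Cd}\,\frac{z_1^{d_1}\cdots z_p^{d_p}}{\varphi_{d_1}\cdots\varphi_{d_p}}.
\end{equation}
When its entries are nonnegative, $C$ is the adjacency matrix of a symmetric quiver, and \eqref{eq:quiver} encodes the motivic Donaldson--Thomas invariants of that quiver \cite{KS11,Efi12}. A power series in variables $y_1,y_2,\dots$ will be called a \emph{quiver series} if it is obtained from \eqref{eq:quiver} by replacing each $z_i$ by one of the variables $y_h$ times a monomial in $q^{\pm1}$ and $a^{\pm1}$. We recall two results, leaving aside conventions about signs.

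\begin{theoremintro}\label{thm:past}
The colored Homflypt polynomials have the following properties.
\begin{enumerate}
\item The series $\sum_r P_{(r)}(K)\,y^r/\varphi_r$ is a quiver series when $K$ is rational \cite{SW21a}, and more generally when $K$ is arborescent \cite{SW21b}.
\item For every knot and every $k$, the function $\lambda\mapsto \bar P_\lambda(K)$ on diagrams with at most $k$ rows is $q$-holonomic \cite{GLL18}.
\end{enumerate}
\end{theoremintro}

The quivers in the first statement have been related to holomorphic discs \cite{EKL20}, to lattice paths \cite{PSS18}, and to the series $F_K$ of knot complements \cite{EGG22}; see \cite{CKN26} for a recent account. The correspondence concerns diagrams with one row, or equivalently one column, and the Homflypt theory. The passage to other colors is raised at the end of \cite{KRSS17} and in the introduction of \cite{SW21b}. We know of no general quiver formula for other diagrams, or for the Kauffman polynomial in any family of colors. The purpose of this paper is to supply both. The right variables turn out to be the numbers
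\[
r_h(\lambda)=\lambda_h-\lambda_{h+1}
\]
of columns of each height $h$.

\begin{theoremintro}[see Theorem \ref{thm:tangle}]\label{thm:main}
Let $K$ be a knot with framing $f$, and let $k\ge1$. In both the Homflypt and the Kauffman theory,
\[
\sum_{\lambda}(-1)^{f|\lambda|}P_\lambda(K)\prod_{h=1}^k\frac{y_h^{\,r_h(\lambda)}}{\varphi_{r_h(\lambda)}}
\]
is a quiver series. The sum is over all Young diagrams with at most $k$ rows.
\end{theoremintro}

Thus each vertex of the quiver has a height, and $P_\lambda(K)$ is a sum over the ways of distributing the columns of $\lambda$ among the vertices of the same height. Raising the framing by one adds $\min(h,h')$ to the entry of $C$ at any two vertices of heights $h$ and $h'$, so for large $f$ the entries are nonnegative. Restricting to a ray gives formulas in one variable, for instance for rectangles with a fixed number of rows.

\begin{corollary}\label{cor:ray}
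For every Young diagram $\mu$, the series $\sum_r(-1)^{fr|\mu|}P_{r\mu}(K)\,y^r/\varphi_r$ is a quiver series, in both theories.
\end{corollary}

For links we use the Ooguri--Vafa partition function, in which the colors are paired with Schur polynomials $s_\lambda$.

\begin{theoremintro}\label{thm:links}
Let $L$ be an oriented link whose components have framings $f_1,\dots,f_l$, and let $Y_1,\dots,Y_l$ be finite sets of variables. In both theories,
\[
\sum_{\lambda^1,\dots,\lambda^l}\bar P_{\lambda^1,\dots,\lambda^l}(L)\prod_{i=1}^l(-1)^{f_i|\lambda^i|}s_{\lambda^i}(Y_i)
\]
is a quiver series.
\end{theoremintro}

For $k=1$, the Homflypt half of Theorem \ref{thm:main} is the formula proposed in \cite{KRSS17}. Our concern is with the remaining cases, which are not formal consequences of that one. To pass from rows to a general diagram by the Jacobi--Trudi formula, one takes an alternating sum and divides by a quantum dimension, and neither operation preserves quiver series in general.

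The main difficulty is the control of denominators. A closed cable of $n$ symmetrized strands has denominator $\varphi_n$, and resolving a diagram produces many such cables, whereas Theorem \ref{thm:main} leaves no room for them. The way we remove them resembles a calculation in the work of Morton, Pokorny and Samuelson on the Kauffman skein algebra of the torus \cite[Section 4]{MPS19}, which builds on \cite{Mor02,She16}. When a strand is moved across a closed symmetrizer or power sum of degree $n$, the error is $q^n-q^{-n}$ times diagrams in which the closed curve has been absorbed into the strand. The quantum group formula for a crossing produces similar factors, for many strands at once. The factors then multiply up to $\varphi_n$, and we arrange the computation so that every closed cable is absorbed at a crossing which cancels its denominator. A second resemblance is that \cite{MPS19} obtains statements about the BMW algebra by lifting them from the Hecke algebra. Here we select the color $\lambda$ in both theories by the same vector, a product of quantum minors of type $A$.

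Two other ingredients have precedents. Our way of refining $q$-multinomial coefficients is modeled on \cite{KRSS19,SW21a,SW21b}, and $R$-matrices were used in \cite{EGG22} to find quivers for $F_K$ when $K$ is a positive braid knot. Splitting off one rank at a time, as we do in Section \ref{sec:cutting}, is in the spirit of Jaeger's composition product \cite{Jae89}.

Our quivers are very large. We prove nothing about the further proposal of \cite{KRSS17} that the vertices should match the generators of a knot homology, which needs modification even for one row \cite{EKL23,Sto24}.

\begin{question}
Can the quivers in Theorem \ref{thm:main} be chosen so that increasing $k$ only adds vertices of the new height? Is there a version for the exceptional Lie algebras?
\end{question}

The paper is organized as follows. Section \ref{sec:background} introduces a class of linear maps adapted to quiver series, and recalls the quantum symmetric algebra. In Section \ref{sec:all} we deduce the theorems from three propositions, whose proofs occupy Sections \ref{sec:crossings} and \ref{sec:cutting}. The Appendix checks our formulas against the framing factor and compares Theorem \ref{thm:main} with work of Kononov and Morozov \cite{KM26}.

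\section{Quiver substitutions and symmetric powers}\label{sec:background}

In this section we define quiver substitutions and show that they are closed under the operations we need. We then collect the required facts about quantum groups.

\subsection{Notation and definitions}
We work over $R=\Q(q,a)$, and $0\in\N$. The skein relations are normalized so that a crossing change has coefficient $q-q^{-1}$ and a positive curl has value $a$. The unknot has value $(a-a^{-1})/(q-q^{-1})$ in the Homflypt theory, and one more than this in the Kauffman theory. For $d\in\N^p$ we write
\[
|d|=\sum_i d_i,\qquad \varphi_d=\prod_i\varphi_{d_i},\qquad \qb{|d|}{d}=\frac{\varphi_{|d|}}{\varphi_d}.
\]
We also write $\qb nj=\varphi_n/\varphi_j\varphi_{n-j}$ and $(z;q^2)_n=\prod_{i=0}^{n-1}(1-zq^{2i})$.

\begin{definition}
A \emph{monomial function} on a lattice is a function
\[
\tau(d)=(-1)^{\sigma(d)}q^{Q(d)+l(d)}a^{l'(d)},
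\]
where $\sigma,l,l'$ are linear forms and $Q$ is a quadratic form, all with integer coefficients. Its \emph{parity} is the function $\sigma+Q$ modulo $2$. A \emph{Gaussian} is a monomial function of parity zero.
\end{definition}

If the parity is zero then the mixed coefficients of $Q$ are even. So the Gaussians on $\Z^p$ are exactly the functions $(-q)^{d\cdot Cd}q^{l(d)}a^{l'(d)}$ with $C$ a symmetric integer matrix. Gaussians are closed under products and under pullback by linear maps. A sublattice defined by homogeneous linear equations is a direct summand, so a Gaussian on such a sublattice extends to the whole lattice.

\subsection{Quiver substitutions}

\begin{definition}\label{def:sub}
Let $x=(x_i)$ and $y=(y_j)$ be finite sets of commuting variables. Suppose given a finite set $B$ of \emph{branches}, each with a \emph{source}, which is one of the $x_i$, and a \emph{target}, which is a monomial $y^{e_b}$. For a Gaussian $G$ on $\Z^B$, define a linear map $T:R[x]\to R[y]$ by
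\[
T(x^n)=\sum_d G(d)\,\frac{\varphi_n}{\varphi_d}\prod_{b\in B}y^{d_be_b}.
\]
The sum is over those $d\in\N^B$ for which the $d_b$ with source $x_i$ add up to $n_i$, for every $i$. Such a map is called a \emph{quiver substitution}.
\end{definition}

The entries of a quiver substitution are Laurent polynomials. Comparing with \eqref{eq:quiver}, we see that $\sum_n f(n)x^n/\varphi_n$ is a quiver series if and only if $x^n\mapsto f(n)$ is a quiver substitution $R[x]\to R$. Tensor products of quiver substitutions are quiver substitutions, and products of quiver series are quiver series.

\begin{lemma}\label{lem:compose}
A composite $S\circ T$ of quiver substitutions is a quiver substitution. Its branches are obtained by taking a branch of $T$ and replacing each factor of its target by the target of a branch of $S$ with that source.
\end{lemma}
\begin{proof}
The coefficient $\qb{|e|}{e}$ counts words of content $e$, with a factor $q^2$ for each inversion. Cutting a word into pieces of lengths $n_1,\dots,n_p$ gives
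\begin{equation}\label{eq:vdm}
\qb{n_1+\dots+n_p}{e}=\sum q^{2Q(e^1,\dots,e^p)}\prod_h\qb{n_h}{e^h},
\end{equation}
summed over $e=e^1+\dots+e^p$ with $|e^h|=n_h$. Here $Q=\sum_{h<h'}\sum_{i>i'}e^h_ie^{h'}_{i'}$. Multiplying by the multinomial coefficient of $n=(n_1,\dots,n_p)$ gives
\begin{equation}\label{eq:mackey}
\qb{|n|}{n}\qb{|n|}{e}=\sum_f q^{2Q(f)}\qb{|n|}{f},
\end{equation}
summed over the matrices $f$ with row sums $n$ and column sums $e$.

In a term of $T(x^n)$, the exponent of $y_j$ is a sum of numbers $d_b$, one for each occurrence of $y_j$ in the target of a branch $b$. The formula for $S$ contains a multinomial coefficient with this sum on top, and we expand it by \eqref{eq:vdm}. For each $b$ we now have one multinomial coefficient with $d_b$ on top for every factor of the target of $b$. Repeated use of \eqref{eq:mackey} merges them into one coefficient $\qb{d_b}{f}$, where $f$ is indexed by the new branches coming from $b$. Its numerator cancels the denominator $\varphi_{d_b}$ in $T$. All earlier summation variables are linear in the vectors $f$, so the remaining factors form a Gaussian.
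\end{proof}

\begin{lemma}\label{lem:examples}
The following maps are quiver substitutions:
\begin{enumerate}
\item any algebra map which sends each variable to a monomial or to $0$;
\item $x^n\mapsto\sum_{|e|=n}\qb ne y^e$;
\item $x^n\mapsto (z;q^2)_n$, where $z$ is a monomial in $q^{\pm1}$ and $a^{\pm1}$;
\item the \emph{matching} $x^my^n\mapsto\delta_{mn}\varphi_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two are immediate. Let $G(n)=(-1)^nq^{n(n-1)}$, which is a Gaussian. The $q$-binomial theorem $(z;q^2)_n=\sum_jG(j)z^j\qb nj$ gives (3). It also gives
\[
\sum_jG(n-j)\,q^{2ij}\qb nj=\prod_{h=0}^{n-1}(q^{2i}-q^{2h})=G(n)\,\varphi_n\qb in .
\]
Together with the inversion formula $\sum_iG(m-i)\qb mi\qb in=\delta_{mn}$, this shows that
\[
\delta_{mn}\varphi_n=G(n)^{-1}\sum_{i,j}G(m-i)\,G(n-j)\,q^{2ij}\qb mi\qb nj,
\]
which is (4).
\end{proof}

The next lemma is the step in which a closed cable will be absorbed.

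\begin{lemma}\label{lem:absorb}
Let $T$ be a quiver substitution. Let $x$ be one of its input variables, and let $t_1,\dots,t_p$ be some of its output variables. Suppose that the target of each branch with source $x$ has total degree one in the $t_i$, and that no other target involves the $t_i$. For a monomial $w$ in the remaining input variables, set
\[
T^\flat(t^{\nn}w)=\frac{\varphi_{\nn}}{\varphi_{|\nn|}}\cdot\bigl(\text{coefficient of }t^{\nn}\text{ in }T(x^{|\nn|}w)\bigr).
\]
Then $T^\flat$ is a quiver substitution.
\end{lemma}
\begin{proof}
If the target of a branch contains $t_i$, delete $t_i$ from the target and make it the source. Keep the Gaussian. The only change in the terms of Definition \ref{def:sub} is that the numerator $\varphi_{|\nn|}$ becomes $\varphi_\nn$.
\end{proof}

Some of our maps are quiver substitutions only up to signs and powers of $q$. We say that a linear map $T$ \emph{has parity $\pi$} if it becomes a quiver substitution when its entries are divided by a monomial function of the input and output exponents with parity $\pi$. By the branches of $T$ we mean those of this quiver substitution.

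\begin{remark}\label{rmk:parity}
An entry of a composite is a sum over intermediate exponents. We may multiply its terms by any Gaussian of all the exponents involved. Indeed, we can record each exponent by a substitution $x\mapsto xx'$, apply the Gaussian at the end, and then set $x'=1$. This does not alter the sources or targets of the branches.

It follows that parities add, in the following sense. Consider a composite of maps which have parities, possibly with a monomial function inserted, and add up all the parities. Suppose that the sum agrees with a parity $\pi$ depending only on the input and output, on a sublattice defined by linear equations which all nonzero terms satisfy. Then the composite has parity $\pi$.
\end{remark}

\subsection{The quantum symmetric algebra}\label{sec:sym}
We treat two cases together:
\[
\text{type }A:\ \ \mathfrak{gl}_N,\ \ a=q^N;\qquad\qquad \text{type }D:\ \ \mathfrak{so}_{2N},\ \ a=q^{2N-1}.
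\]
Weights lie in $\Z^N$, with orthonormal basis $\epsilon_1,\dots,\epsilon_N$. The simple roots are $\alpha_i=\epsilon_i-\epsilon_{i-1}$ for $2\le i\le N$, together with $\alpha_1=\epsilon_2+\epsilon_1$ in type $D$. For $j\ge2$, let $\Phi_j$ and $W_j$ be the positive roots and the Weyl group generated by the $\alpha_i$ with $i\le j$. For $j\ge 3$, the elements of $\Phi_j\setminus\Phi_{j-1}$ are called the \emph{top roots} of $\Phi_j$. They are the roots of the form $\epsilon_j\pm\epsilon_i$ with $i<j$, and $W_{j-1}$ permutes them transitively.

We use the conventions of \cite{Jan96} for the quantum group, so that
\[
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
Let $V_\lambda$ be the simple module with highest weight $\lambda_1\epsilon_N+\lambda_2\epsilon_{N-1}+\cdots$. For fixed colors and all large $N$, the colored Homflypt and Kauffman invariants specialize to the Reshetikhin--Turaev invariants \cite{RT90} of the modules $V_\lambda$, in types $A$ and $D$ respectively \cite{AM98,Wen90,BB01}. These specializations determine the two-variable invariants.

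The vector representation $V$ has a basis of \emph{letters}: $x_i$ of weight $\epsilon_i$, and in type $D$ also $x_{-i}$ of weight $-\epsilon_i$, for $1\le i\le N$. To each simple root belong one or two \emph{doublets} $(y,x)$ of letters:
\[
\alpha_i\ (i\ge2):\ (x_{i-1},x_i),\ (x_{-i},x_{-(i-1)});\qquad \alpha_1:\ (x_{-2},x_1),\ (x_{-1},x_2).
\]
We have $E_iy=x$ and $F_ix=y$ for these doublets, and $E_i$ and $F_i$ kill all other letters. In type $A$, negative letters are always to be omitted.

Let $M=\bigoplus_rM^r$ be the quotient of the tensor algebra of $V$ by the ideal generated by $V_{(1,1)}\subset V\otimes V$. It has a basis of \emph{monomials}, namely the products of letters with weakly increasing indices \cite{FRT90}. In particular $M^r$ has the character of the $r$th symmetric power. Among its relations are $xy=qyx$ for each doublet, $x_ix_{i'}=qx_{i'}x_i$ for $i>i'>0$, and $x_1x_{-1}=x_{-1}x_1$. We write $M_j$ for the span of the monomials in the letters $x_{\pm i}$ with $i\le j$.

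Fix a simple root, and drop its index. In a monomial the two letters of a doublet are adjacent, after exchanging $x_1$ and $x_{-1}$ in the case of $\alpha_1$. So for the action of $E$, $F$ and $K$, the algebra $M$ with its basis is a tensor product of \emph{blocks}. A block is either spanned by the powers of one letter, with trivial action, or by the products $y^bx^c$ for a doublet. In the second case the Leibniz rule gives, for the divided powers,
\begin{equation}\label{eq:doublet}
\begin{aligned}
E^{(n)}y^bx^c&=q^{-n(b-n)}\qb bn\,y^{b-n}x^{c+n},\\
F^{(n)}y^bx^c&=q^{-n(c-n)}\qb cn\,y^{b+n}x^{c-n}.
\end{aligned}
\end{equation}

\subsection{The formula for a crossing}
Choose a reduced word for the longest element of each $W_j$ which extends the word chosen for $W_{j-1}$. The braid automorphisms $T_i$ then define root vectors $E_\beta$ and $F_\beta$. Set
\begin{equation}\label{eq:theta}
\Theta_\beta=\sum_nq^{-n^2}\varphi_n\,F_\beta^{(n)}\otimes E_\beta^{(n)},\qquad
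\Theta_\beta^{-1}=\sum_n(-q)^{-n}\varphi_n\,F_\beta^{(n)}\otimes E_\beta^{(n)},
\end{equation}
and let $\Theta$ be the product of the $\Theta_\beta$, in the order opposite to that of the reduced word. If $w$ and $w'$ have weights $\mu$ and $\mu'$, a negative crossing sends $w\otimes w'$ to $q^{-(\mu,\mu')}\Theta(w'\otimes w)$. A positive crossing acts by the inverse. See \cite{KR90} and \cite[7.3, 8.30]{Jan96}.

So a crossing is a sum of terms indexed by $\nn\in\N^{\Phi_N}$. In the term $\nn$, one strand is acted on by an ordered product $E(\nn)$ of the $E_\beta^{(n_\beta)}$, and the other by the corresponding product $F(\nn)$. The order depends on the sign of the crossing, which we omit from the notation.

\begin{remark}
By \eqref{eq:doublet}, the term $n=1$ of \eqref{eq:theta} acts on a cable $x^r$ with the factor $\pm(q^r-q^{-r})$. This is the factor which appears in \cite[Section 4]{MPS19} when one strand crosses a symmetrizer. The factor $\varphi_n$ is its counterpart for $n$ strands.
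\end{remark}

\subsection{Rescaling the basis}
Put $\ip\mu\nu=\sum_{i>j}\mu_i\nu_j$, and let $|\mu|$ be the sum of the coordinates of $\mu$. Then
\begin{equation}\label{eq:form}
\ip\mu\nu+\ip\nu\mu+(\mu,\nu)=|\mu|\,|\nu|.
\end{equation}
For a root $\beta$, the number $|\beta|$ is even and $\ip\beta\beta$ is odd. Inside these brackets a letter stands for its weight. For a word $w=w_1\cdots w_p$ in the letters, let
\[
\chi(w)=\sum_{h<h'}\ip{w_h}{w_{h'}}+\#\{h\mid w_h=x_{-i}\text{ with $i>0$ even}\}\pmod 2 .
\]
A tensor product of monomials is read as one word. Since $\ip{\epsilon_i}{\epsilon_i}=0$, the function $\chi$ is the reduction of an integral quadratic form $\tilde\chi$ in the exponents.

From now on we identify each tensor product of blocks, or of copies of $M$, with a polynomial ring by means of the \emph{rescaled basis} $q^{\tilde\chi(w)}w$. A different lift $\tilde\chi$ changes this basis by a Gaussian. The rescaled basis of $W_1\otimes W_2$ differs from the product of the rescaled bases by a monomial function of parity $\ip{\mu_1}{\mu_2}$, where $\mu_1$ and $\mu_2$ are the weights of the two factors.

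\section{All colors}\label{sec:all}

In this section we state three propositions and use them to prove a theorem about tangles, which contains the results of the introduction. The first proposition describes a crossing. We record the index $\nn$ using variables $t_\beta$, which we call \emph{marks}.

\begin{proposition}\label{prop:crossing}
Let $2\le j\le N_0\le N$, and fix the sign of a crossing.
\begin{enumerate}
\item The maps $\sum_\nn E(\nn)t^\nn$ and $\sum_\nn F(\nn)t^\nn$ on $M_{N_0}$, with $\nn\in\N^{\Phi_j}$, become quiver substitutions $\cE_j$ and $\cF_j$ when their entries are divided by suitable monomial functions. An entry of the term $\nn$ of the crossing is $\tau\varphi_\nn$ times the corresponding entries of $\cE_j$ and $\cF_j$. Here $\tau$ is a monomial function whose parity is the product of the degrees of the two strands. None of these data depend on $N$.
\item Let $j\ge3$. Restrict $\cF_j$ to $M_j$, and follow it by $x_{\pm j}\mapsto0$. Then every branch with source $x_j$ carries exactly one mark of a top root of $\Phi_j$, and no other branch carries any. The same holds for $\cE_j$, with the source $x_{-j}$ in place of $x_j$.
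\end{enumerate}
\end{proposition}

The second proposition selects the color $\lambda$. Let $\varepsilon$ be the linear form on $M^{\lambda_1}\otimes\dots\otimes M^{\lambda_k}$ which takes the coefficient of $x_1^{\lambda_1}\otimes\dots\otimes x_k^{\lambda_k}$. Note that $\chi$ vanishes on this word.

\begin{proposition}\label{prop:vector}
For the diagrams $\lambda$ with at most $k$ rows there are vectors $v_\lambda\in M^{\lambda_1}\otimes\dots\otimes M^{\lambda_k}$, written in the letters $x_1,\dots,x_k$ and independent of $N>k$, with the following properties.
\begin{enumerate}
\item The vector $v_\lambda$ has weight $\sum_h\lambda_h\epsilon_h$, lies in a submodule isomorphic to $V_\lambda$, and satisfies $\varepsilon(v_\lambda)=1$.
\item The map $y^{r(\lambda)}\mapsto v_\lambda$ is a quiver substitution $R[y_1,\dots,y_k]\to M^{\otimes k}$.
\end{enumerate}
\end{proposition}

Now take a braid diagram and close up, to the right, all but its leftmost $k\ge0$ strands. Assume that in the resulting tangle the arc which starts at the $h$th lower endpoint ends at the $h$th upper endpoint, for each $h\le k$. Let $c$ be the number of closed components. Color the $h$th arc by $M^{\lambda_h}$ and the closed components by $M^{m_1},\dots,M^{m_c}$. The tangle defines an endomorphism $\Gamma$ of $M^{\lambda_1}\otimes\dots\otimes M^{\lambda_k}$, and we set
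\[
J_N(\lambda,m)=\varepsilon(\Gamma v_\lambda).
\]

The crossings divide the diagram into \emph{edges}. A \emph{state} assigns a monomial of the correct degree to each edge and a vector $\nn$ to each crossing, with $x_h^{\lambda_h}$ on the last edge of the $h$th arc. Its \emph{amplitude} is the product of the corresponding coefficient of $v_\lambda$, the corresponding entries of the terms of the crossings, and the value of $\varepsilon$. The amplitude does not change if the basis is rescaled at any level of the braid.

Fix $N_0\ge k$. A \emph{system of cuts} consists of an edge $e_j$ and a sign $\sigma_j$ for each $j$ with $k<j\le N_0$; the edges need not be distinct. We call $x_{\sigma_jj}$ the \emph{cut letter}. A state is \emph{admissible} if, for each $j$, the monomial on $e_j$ contains no letter $x_{\sigma_ji}$ with $i>j$. We write $n_j$ for the exponent of the cut letter in this monomial. In type $A$, a negative cut imposes no condition and has $n_j=0$.

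\begin{proposition}\label{prop:cut}
For any system of cuts and any $N>N_0$,
\begin{equation}\label{eq:cut}
J_N(\lambda,m)=\sum_{\text{\rm admissible states}}\text{\rm amplitude}\cdot\theta\cdot\prod_{j=k+1}^{N_0}\frac{(q^{2N-2j+2};q^2)_{n_j}}{\varphi_{n_j}},
\end{equation}
where $\theta$ is a power of $q$ depending on the state. On the states of nonzero amplitude whose monomials all lie in $M_{N_0}$, we have $\theta=q^{l}a^{l'}$, where $l$ and $l'$ are integral linear forms in the exponents which do not depend on $N$.
\end{proposition}

Propositions \ref{prop:crossing} and \ref{prop:vector} are proved in Section \ref{sec:crossings}, and Proposition \ref{prop:cut} in Section \ref{sec:cutting}. The factor $q^{2N}$ in \eqref{eq:cut} equals $a^2$ in type $A$ and $aq$ in type $D$.

We now choose the cuts, assuming that $k+2c\ge2$. Pick a base edge on each closed component. On the $i$th base edge put a positive cut with index $k+2i-1$ and a negative cut with index $k+2i$. Next, travel along the arcs in turn, and then once around each closed component, starting and finishing in the middle of its base edge. Each crossing is visited twice. Label the crossings by $k+2c+1,\dots,N_0$ in the \emph{reverse} order of their second visits. Let $e_j$ be the edge which leads into the second visit of crossing $j$. Take $\sigma_j=+$ if the strand is acted on by $F(\nn)$ at that visit, and $\sigma_j=-$ if it is acted on by $E(\nn)$.

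\begin{lemma}\label{lem:confine}
Consider an admissible state with nonzero amplitude. All of its monomials lie in $M_{N_0}$. At crossing $j$ the vector $\nn$ is supported on $\Phi_j$, and the second visit takes a monomial in $M_j$ to a monomial in $M_{j-1}$.
\end{lemma}
\begin{proof}
For a point $p$ of the journey, let $j(p)$ be the label of the next second visit, or $k+2c$ if there is none. We travel backwards, and show that the monomial at $p$ lies in $M_{j(p)}$. At the end of an arc or a closed component it lies in $M_{k+2c}$, by the definition of a state or by the two cuts on the base edge.

Suppose we reach the second visit of crossing $j$, so that the outgoing monomial lies in $M_{j-1}$. Say $\sigma_j=+$. By the description of the blocks, if a monomial contains a letter $x_{-i}$ with $i\ge j$, then so does every monomial in its image under any of the $F_{i'}$. So the incoming monomial has no such letter, and by admissibility it lies in $M_j$. The case $\sigma_j=-$ is the same, using the $E_{i'}$ and the positive letters. It follows that $\sum n_\beta\beta$ involves no $\epsilon_i$ with $i>j$. The last nonzero coordinate of every positive root is $+1$, so $\nn$ is supported on $\Phi_j$.

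Suppose we reach the first visit of crossing $j$. We have already passed its second visit, so $j\le j(p)$ and $\nn$ is supported on $\Phi_j$. The operators $E(\nn)$ and $F(\nn)$ therefore do not change the exponent of any $x_{\pm i}$ with $i>j(p)$. This completes the induction.
\end{proof}

Let $\omega$ be the sum, over all arcs and closed components, of the self-writhe times the degree of the color.

\begin{theorem}\label{thm:tangle}
Assume $k+2c\ge2$. In each of the two types there is a quiver substitution $S:R[y_1,\dots,y_k,z_1,\dots,z_c]\to R$ such that $S(y^{r(\lambda)}z^m)$ specializes to $(-1)^\omega\varphi_m\,J_N(\lambda,m)$ for all $\lambda$, all $m$ and all $N>N_0$.
\end{theorem}
\begin{proof}
We start from \eqref{eq:cut}, keeping only the states described in Lemma \ref{lem:confine}. Use the rescaled basis at every level of the braid. A crossing preserves the total weight of its two strands, and $v_\lambda$ has the same weight as the word selected by $\varepsilon$. So in each case the terms of $\chi$ which involve other strands do not change.

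By Proposition \ref{prop:crossing}(1), a term of $(-1)^\omega\varphi_mJ_N$ is then the product of the following factors:
\begin{itemize}
\item the number $\varphi_m$, and a coefficient of $v_\lambda$;
\item for each crossing $j$, the number $\varphi_\nn$, an entry of $\cE_j$ and an entry of $\cF_j$;
\item for each cut, the quotient $(q^{2N-2j+2};q^2)_{n_j}/\varphi_{n_j}$;
\item a monomial function $G$ of the state and the colors, independent of $N$.
\end{itemize}
The parity of $G$ is $\omega$ plus the sum, over all crossings, of the product of the two degrees. Two different components cross an even number of times, and the self-crossings cancel $\omega$. So $G$ is a Gaussian on the lattice defined by the linear conditions on states, and we extend it to a Gaussian of all the exponents.

We now build $S$ by following the journey. Begin with $y^{r(\lambda)}\mapsto v_\lambda$, which puts a monomial at the start of each arc. Then apply the following maps, each of which leaves all other variables alone.

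\smallskip
\noindent\emph{At the first visit of crossing $j$.} Apply $\cE_j$ or $\cF_j$, whichever acts on this strand, and keep the marks $t_\beta$.

\smallskip
\noindent\emph{At the second visit of crossing $j$.} Send the letters outside $M_j$ to $0$. Remove the cut letter, sending its $n$th power to $(q^{2N-2j+2};q^2)_n$. Let $T$ be the map in Proposition \ref{prop:crossing}(2) for this strand. Apply the map $T^\flat$ of Lemma \ref{lem:absorb} to the remaining letters and to the top marks kept from the first visit. This produces a new monomial, and a second set of marks for the roots in $\Phi_{j-1}$. Match these with the marks from the first visit, using Lemma \ref{lem:examples}(4). Together, $T^\flat$ and the matchings supply an entry of $T$ and the factor $\varphi_\nn/\varphi_{n_j}$, where $n_j$ is taken to be the sum of the $n_\beta$ over the top roots.

\smallskip
\noindent\emph{At the end of the $h$th arc.} Send $x_h$ to $1$ and the other letters to $0$.

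\smallskip
\noindent\emph{At the start of the $i$th closed component.} Apply $z_i^{m_i}\mapsto\sum_e\qb{m_i}{e}x^e\tilde x^e$. Here $x$ runs over the letters allowed by the two cuts on the base edge, and $\tilde x$ is a copy of $x$ which we keep.

\smallskip
\noindent\emph{At the end of that component.} Send the letters which are not allowed to $0$. Remove the two cut letters as above, and send their copies to $1$. Match every other letter with its copy. Together with the previous step, this supplies the factor $\varphi_{m_i}/\varphi_{n_j}\varphi_{n_{j+1}}$, where $j=k+2i-1$ and the two exponents are read from $e$.

\smallskip
Finally, insert $G$ as in Remark \ref{rmk:parity}. By Lemmas \ref{lem:compose}, \ref{lem:examples} and \ref{lem:absorb}, the composite $S$ is a quiver substitution.

Each nonzero term of $(-1)^\omega\varphi_mJ_N$ occurs exactly once in $S(y^{r(\lambda)}z^m)$. Here we use Proposition \ref{prop:crossing}(2), which shows that in such a term the exponent of the cut letter at crossing $j$ is the number of top marks. It remains to show that no other terms occur, since $S$ omits two kinds of conditions. At each cut, it does not require the exponent of the cut letter which arrives to equal the exponent $n_j$ which leaves. At the end of the $h$th arc, it does not require the exponent of $x_h$ to be $\lambda_h$.

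Consider a nonzero term of $S$, and add up the changes of weight along the journey. The two visits of a crossing contribute $\sum n_\beta\beta$ and $-\sum n_\beta\beta$. The discrepancy at cut $j$ contributes a multiple of $\epsilon_j$, and the indices $j$ are distinct and greater than $k$. The total is the weight at the ends of the arcs minus the weight at their starts, which lies in the span of $\epsilon_1,\dots,\epsilon_k$. So every discrepancy is zero. The degree is then constant along each arc, which gives the conditions of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:ray}]
We may assume $k\ge2$, because setting a variable equal to zero preserves quiver series. Write $K$ as a closed braid, stabilized so that its writhe is $f$. Open the leftmost strand, and replace the diagram by $k$ parallel copies. Then $c=0$ and $\omega=f|\lambda|$. The map $\Gamma$ is the invariant of the long knot colored by $M^{\lambda_1}\otimes\dots\otimes M^{\lambda_k}$. By naturality, it acts on any submodule isomorphic to $V_\lambda$ by the specialization of $P_\lambda(K)$, for $N$ large. By Proposition \ref{prop:vector}(1), this scalar is $J_N(\lambda)$. Hence $S(y^{r(\lambda)})=(-1)^{f|\lambda|}P_\lambda(K)$, which proves the theorem. For the corollary, precompose $S$ with $y\mapsto \prod_h y_h^{r_h(\mu)}$.
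\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Write $L$ as a closed braid with the correct self-writhes. Replace its $i$th component by parallel copies, one for each variable in $Y_i$, and apply Theorem \ref{thm:tangle} with $k=0$. This shows that $\sum_m(-1)^\omega J_N(m)y^m$ is the specialization of a quiver series which does not depend on $N$. For large $N$, the identities of Cauchy and Littlewood (see \cite{KT87}) say that in the representation ring
\[
\sum_\lambda[V_\lambda]\,s_\lambda(y_1,\dots,y_p)=D(y)\prod_{h=1}^p\ \sum_{r\ge0}[M^r]\,y_h^r,
\]
where $D=1$ in type $A$ and $D=\prod_{h\le h'}(1-y_hy_{h'})$ in type $D$. Since $D(-y)=D(y)$, it remains to see that $1-yy'$ is a quiver series. This follows from Lemmas \ref{lem:compose} and \ref{lem:examples}, because
\[
1-yy'=\sum_{m,n}\delta_{mn}\varphi_n\cdot q^{2n}(q^{-2};q^2)_n\,\frac{y^m(y')^n}{\varphi_m\varphi_n}.\qedhere
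\]
\end{proof}

\section{Crossings and minors}\label{sec:crossings}

In this section we prove Propositions \ref{prop:crossing} and \ref{prop:vector}. We first treat a simple root by direct calculation, and then use the braid group action to reach the other roots. All calculations with parities are modulo $2$, so that $n^2=n$.

\subsection{Simple roots}
Fix a simple root $\beta$, with reflection $s$. Let $T$ be the corresponding braid operator on modules, denoted $T''_{i,1}$ in \cite{Lus93}. Conjugation by $T$ induces the braid automorphism \cite[8.13]{Jan96}. By \cite[5.2.2, 5.3.4]{Lus93}, it acts on the block of a doublet and on a tensor product by
\begin{equation}\label{eq:T}
T(y^bx^c)=(-q)^cq^{bc}\,y^cx^b,\qquad T|_{W_1\otimes W_2}=(T\otimes T)\,\Theta_\beta^{-1}.
\end{equation}
For a weight $\mu$, put $u=\ip\beta\mu$, $v=\ip\mu\beta$ and $\psi(\mu)=uv+v$. By \eqref{eq:form} we have $(\beta,\mu)=u+v$, and so $s\mu=\mu+(u+v)\beta$. Using $\ip\beta\beta=1$, we find for two weights
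\begin{equation}\label{eq:polar}
\ip{s\mu_1}{s\mu_2}+\ip{\mu_1}{\mu_2}=u_1v_2+v_1u_2=\psi(\mu_1+\mu_2)+\psi(\mu_1)+\psi(\mu_2).
\end{equation}

\begin{lemma}\label{lem:simple}
On any tensor product of blocks, the maps
\[
\sum_nE^{(n)}t^n,\qquad\sum_nF^{(n)}t^n,\qquad T,\qquad T^{-1}
\]
have parities $nu+n$, $nv+n$, $\psi(\mu)$ and $\psi(s\mu)$, where $\mu$ is the weight of the input. A branch of the first map either fixes a letter or is $y\to tx$ for a doublet. A branch of the second either fixes a letter or is $x\to ty$. A branch of $T^{\pm1}$ takes a letter to a letter of the same block.
\end{lemma}
\begin{proof}
We use induction on the number of blocks. The statements about branches will be visible from the formulas and Lemma \ref{lem:compose}. On a block with one letter, all four maps are the identity, only $n=0$ occurs, and $\psi(\mu)=0$ because $u=v$.

For a doublet $(y,x)$, put $\eta=\ip yx$, so that $\ip xy=\eta+1$. The list in Section \ref{sec:sym} shows that $\eta$ is also the number of letters in the doublet of the form $x_{-i}$ with $i>0$ even. For the vector $y^bx^c$ we have
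\[
u=\eta(b+c)+b,\qquad v=\eta(b+c)+c,\qquad uv=bc .
\]
Both $E^{(n)}$ and $F^{(n)}$ change $\chi$ by $\eta n(b+c)$, and $T$ changes it by $\eta(b+c)$. The monomial factors in \eqref{eq:doublet} and \eqref{eq:T} have parities $nb+n$, $nc+n$ and $c+bc$. Adding the changes in $\chi$ gives $nu+n$, $nv+n$ and $\psi(\mu)$. Since $T$ permutes the basis up to scalars, the claim for $T^{-1}$ follows.

Now suppose the lemma holds for $W_1$ and $W_2$. We have
\begin{align*}
\Delta E^{(n)}&=\sum_{n_1+n_2=n}q^{n_1n_2}E^{(n_1)}K^{n_2}\otimes E^{(n_2)},\\
\Delta F^{(n)}&=\sum_{n_1+n_2=n}q^{-n_1n_2}F^{(n_1)}\otimes K^{-n_1}F^{(n_2)}.
\end{align*}
In both cases $\ip{\mu_1}{\mu_2}$ changes by $n_1u_2+n_2v_1+n_1n_2$. The two terms $n_1n_2$ cancel, and the total parities are
\begin{align*}
n_2(u_1+v_1)+(n_1u_1+n_2u_2+n)+(n_1u_2+n_2v_1)&=n(u_1+u_2)+n,\\
n_1(u_2+v_2)+(n_1v_1+n_2v_2+n)+(n_1u_2+n_2v_1)&=n(v_1+v_2)+n.
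\end{align*}
By Remark \ref{rmk:parity} this proves the first two claims.

By \eqref{eq:theta}, the map $\Theta_\beta^{\pm1}$ is obtained by applying $\sum F^{(n)}t^n$ to $W_1$ and $\sum E^{(n)}(t')^n$ to $W_2$, matching $t$ with $t'$, and inserting a monomial function of parity $n$. Including the change in $\ip{\mu_1}{\mu_2}$, its parity is
\begin{equation}\label{eq:thetaparity}
n+(nv_1+n)+(nu_2+n)+(nu_2+nv_1+n)=0 .
\end{equation}
By \eqref{eq:polar}, the maps $T\otimes T$ and $T^{-1}\otimes T^{-1}$ have parities $\psi(\mu)$ and $\psi(s\mu)$, where $\mu=\mu_1+\mu_2$. The last two claims now follow from \eqref{eq:T}.
\end{proof}

\subsection{The other roots}

\begin{lemma}\label{lem:top}
If $\beta$ is a top root of $\Phi_j$, then some word in the $T_i^{\pm1}$ with $i<j$ takes $E_j$ to $E_\beta$ and $F_j$ to $F_\beta$.
\end{lemma}
\begin{proof}
By our choice of reduced words, $E_\beta=T_{w_0}T_w(E_i)$ for some $i$, where $w_0$ is the longest element of $W_{j-1}$ and $w$ has minimal length in $W_{j-1}w$. Since $w\alpha_i$ is a top root, there is $w'\in W_{j-1}$ with $w'w\alpha_i=\alpha_j$. The lengths of $w'$ and $w$ add, so $T_{w'}T_w=T_{w'w}$. If an element of the Weyl group takes $\alpha_i$ to $\alpha_j$, then its braid automorphism takes $E_i$ to $E_j$, and likewise $F_i$ to $F_j$ \cite[8.20]{Jan96}. So $T_{w_0}T_{w'}^{-1}$ is the required word.
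\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crossing}]
We write each pair $E_\beta,F_\beta$ as a conjugate of a simple pair, using Lemma \ref{lem:top}; the roots in $\Phi_2$ are already simple. We claim that $\sum E_\beta^{(n)}t^n$ and $\sum F_\beta^{(n)}t^n$ have parities
\begin{equation}\label{eq:rootparity}
n\ip\beta\mu+c_\beta n\qquad\text{and}\qquad n\ip\mu\beta+c_\beta n,
\end{equation}
with the same constant $c_\beta$. For a simple pair this is Lemma \ref{lem:simple}. Suppose it holds for a pair of weights $\pm\beta$, and conjugate by a braid operator $T$, with associated $s$ and $\psi$. On an input of weight $s\mu$, the first map acquires the parity
\[
\psi(\mu)+n\ip\beta\mu+c_\beta n+\psi(\mu+n\beta)=n\ip{s\beta}{s\mu}+(c_\beta+\psi(\beta))\,n,
\]
by \eqref{eq:polar}. The same calculation, with the arguments of \eqref{eq:polar} exchanged, applies to the second map and gives the same constant. For conjugation by $T^{-1}$ we replace $\psi$ by $\psi\circ s$, which also satisfies \eqref{eq:polar}. This proves the claim.

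All weights which occur in $E(\nn)$ or $F(\nn)$ are linear functions of $\nn$ and the input. So composing the maps for the roots in $\Phi_j$ gives $\cE_j$ and $\cF_j$. In a term of the crossing, each factor $\Theta_\beta^{\pm1}$ contributes parity zero, by the calculation \eqref{eq:thetaparity} with the two terms $c_\beta n$ cancelling. The exchange of the two tensor factors, together with $q^{\pm(\mu,\mu')}$, contributes
\[
\ip{\mu}{\mu'}+\ip{\mu'}{\mu}+(\mu,\mu')=|\mu|\,|\mu'|.
\]
Modulo $2$ this is the product of the degrees. The number $N$ occurs in none of these formulas, so (1) is proved.

For (2), call the letters of $M_{j-1}$ \emph{inner}. By Lemma \ref{lem:simple}, the branches for a root in $\Phi_{j-1}$ fix $x_{\pm j}$ and take inner letters to inner letters, up to marks. The same is true for $T_i^{\pm1}$ with $i<j$. By Lemma \ref{lem:top}, the branches of $\sum F_\beta^{(n)}t_\beta^n$ for a top root $\beta$ therefore have the forms
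\[
x_j\to x_j,\quad x_j\to t_\beta\cdot\text{inner},\quad \text{inner}\to\text{inner},\quad\text{inner}\to t_\beta x_{-j},\quad x_{-j}\to x_{-j}.
\]
Consider a chain of branches which ends in an inner letter. If it starts at $x_j$, it picks up exactly one top mark. Otherwise it starts at an inner letter and picks up none. For $\cE_j$ the roles of $x_j$ and $x_{-j}$ are exchanged.
\end{proof}

\subsection{Powers of quantum minors}
Let $M^+\subset M$ be the subalgebra generated by $x_1,\dots,x_k$. It is the same in both types, and we use the braiding of $\mathfrak{gl}_k$ on it. This braiding makes $\cO=(M^+)^{\otimes k}$ into a module algebra. If $x_{hi}$ denotes the letter $x_i$ in the $h$th factor, then $\cO$ is the algebra of quantum matrices. For $h<h'$ and $i<i'$ its relations are
\begin{gather*}
x_{hi'}x_{hi}=qx_{hi}x_{hi'},\qquad x_{h'i}x_{hi}=qx_{hi}x_{h'i},\qquad x_{h'i}x_{hi'}=x_{hi'}x_{h'i},\\
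x_{h'i'}x_{hi}=x_{hi}x_{h'i'}+(q-q^{-1})x_{hi'}x_{h'i}.
\end{gather*}
A monomial of $\cO$ has a weight $\mu\in\Z^k$, and a vector $\nu\in\Z^k$ of degrees in the $k$ factors.

\begin{lemma}\label{lem:mult}
Give $\cO\otimes\cO$ the product of the rescaled bases. Then the multiplication $\cO\otimes\cO\to\cO$ has parity $\ip{\mu}{\mu'}+\ip{\nu}{\nu'}$.
\end{lemma}
\begin{proof}
Passing to the rescaled basis of $(M^+)^{\otimes2k}$ contributes $\ip{\mu}{\mu'}$. We then braid the $h$th factor of the left copy past the $h'$th factor of the right copy, for all $h>h'$. By Proposition \ref{prop:crossing}(1) and Lemma \ref{lem:examples}(4), this braiding has parity $\nu_h\nu'_{h'}$. Finally we multiply adjacent factors by the rule $x^ex^{e'}=q^{\ip{e}{e'}}x^{e+e'}$. This changes $\chi$ by $\ip e{e'}$, so it has parity zero.
\end{proof}

Let $D_j=\sum_{w\in S_j}(-q)^{-\ell(w)}x_{1,w(1)}\cdots x_{j,w(j)}$ be the leading quantum minor of size $j$. Let $A_i$ be the minor obtained from $D_j$ by deleting the first row and the $i$th column. We use three standard facts \cite[Ch.\ 4--5]{PW91}: the element $D_j$ commutes with all $x_{hi}$ with $h,i\le j$; we have $D_j=\sum_i(-q)^{1-i}x_{1i}A_i$; and $A_iA_{i'}=qA_{i'}A_i$ for $i<i'$.

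\begin{lemma}\label{lem:det}
The map $y^r\mapsto D_j^r$ is a quiver substitution.
\end{lemma}
\begin{proof}
We use induction on $j$, the case $j=1$ being clear. The relations of $\cO$ and the function $\chi$ depend only on the relative order of the rows and columns, so the inductive hypothesis applies to each $A_i$.

The first two facts give $D_j^r=\sum_i(-q)^{1-i}x_{1i}D_j^{r-1}A_i$. Iterating, we obtain a sum over the words $x_{1i_1}\cdots x_{1i_r}A_{i_r}\cdots A_{i_1}$. Sorting such a word costs $q^2$ for each inversion of $(i_1,\dots,i_r)$, so
\[
D_j^r=\sum_{|e|=r}\qb re\,(-q)^{\sum_i(1-i)e_i}\,\bigl(x_{11}^{e_1}\cdots x_{1j}^{e_j}\bigr)\,A_j^{e_j}\cdots A_1^{e_1}.
\]
By Lemma \ref{lem:mult} and Remark \ref{rmk:parity}, it remains to check that the total parity is zero. Put $\one=\epsilon_1+\dots+\epsilon_j$. Then $A_i$ has weight $\one-\epsilon_i$ and degree vector $\one-\epsilon_1$, so the multiplications contribute
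\[
\sum_{i,i'}e_ie_{i'}\ip{\epsilon_i}{\one-\epsilon_{i'}}+\sum_{i<i'}e_ie_{i'}\left(\ip{\one-\epsilon_{i'}}{\one-\epsilon_i}+\tbinom{j-1}2\right).
\]
The coefficient of $e_i^2$ is $i-1$, which cancels the parity of the sign. For $i<i'$ the coefficient of $e_ie_{i'}$ is
\[
(i-1)+(i'-2)+\left(\tbinom j2-(i'-1)-(j-i)+1\right)+\tbinom{j-1}2=2(i-1)+2\tbinom{j-1}2,
\]
which is even.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vector}]
Set $v_\lambda=D_1^{r_1(\lambda)}\cdots D_k^{r_k(\lambda)}$. The weight of each factor equals its degree vector, so the parity in Lemma \ref{lem:mult} vanishes for these products. Together with Lemma \ref{lem:det}, this proves (2).

The weight and degree vector of $v_\lambda$ are both $(\lambda_1,\dots,\lambda_k)$. The form $\varepsilon$ is a restriction of the algebra map $x_{hi}\mapsto\delta_{hi}$, which sends each $D_j$ to $1$. So $\varepsilon(v_\lambda)=1$. Each $D_j$ is the lowest weight vector of a quantum exterior power, so $v_\lambda$ is killed by $F_2,\dots,F_k$. It is killed by the $F_i$ with $i>k$ because of the letters it contains. Hence $v_\lambda$ generates a simple module for $\mathfrak{gl}_N$, with highest weight $\lambda_1\epsilon_N+\lambda_2\epsilon_{N-1}+\cdots$. This proves (1) in type $A$. In type $D$, the highest weight vector of this module contains only positive letters. So it is also killed by $E_1$, and it generates a copy of $V_\lambda$ containing $v_\lambda$.
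\end{proof}

\section{Cutting the strands}\label{sec:cutting}

In this section we prove Proposition \ref{prop:cut}. We write $J_N$ as a quantum trace for a subalgebra of type $A$, and then apply Schur's lemma at each cut, lowering the rank of the subalgebra by one each time.

For $j\ge1$, let $U_j\cong U_q(\mathfrak{sl}_{N-j+1})$ be generated by the $E_i,F_i,K_i^{\pm1}$ with $i>j$. Let $2\rho_j$ be the sum of its positive roots, and let $\kappa_j$ act on vectors of weight $\mu$ by $q^{-(2\rho_j,\mu)}$. Define $\kappa$ in the same way for the whole quantum group. Suppose $g$ is a $U_j$-endomorphism of a tensor product $W_1\otimes W_2$ of finite-dimensional modules. Then the partial traces $\tr_{W_2}(g(1\otimes\kappa_j))$ and $\tr_{W_1}(g(\kappa_j^{-1}\otimes1))$ are $U_j$-endomorphisms. Since $\kappa_j$ and $\kappa_j^{-1}$ have the same trace on each simple module, it follows that
\begin{equation}\label{eq:spherical}
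\tr\bigl(g\,(\kappa_j\otimes\kappa_j)\bigr)=\tr\bigl(g\,(\kappa_j^{-1}\otimes\kappa_j)\bigr).
\end{equation}

As a $U_j$-module, $M=S_-\otimes M_{j-1}\otimes S_+$. Here the middle factor is trivial, and $S_\pm$ is spanned by the monomials in the letters $x_{\pm i}$ with $i\ge j$. Each nonzero graded piece $S^n_\pm$ is simple, with quantum dimension
\begin{equation}\label{eq:dim}
d_{j,n}=q^{(j-N)n}\,\frac{(q^{2N-2j+2};q^2)_n}{\varphi_n}.
\end{equation}
The projection $p$ of $S^n_\pm$ onto the monomial $x_{\pm j}^n$ commutes with $U_{j+1}$. So does the operator $Z_j=\kappa_j\kappa_{j+1}^{-1}$, which acts on vectors of weight $\mu$ by
\begin{equation}\label{eq:Z}
q^{(N-j)\mu_j-\sum_{i>j}\mu_i}.
\end{equation}

\begin{lemma}\label{lem:onecut}
If $g$ is a $U_j$-endomorphism of $W_1\otimes S^n_\pm\otimes W_2$, then
\[
\tr(g\,\kappa_j)=d_{j,n}\,\tr\bigl(g\,(Z_j^{-1}\otimes p\otimes Z_j)\,\kappa_{j+1}\bigr).
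\]
\end{lemma}
\begin{proof}
By \eqref{eq:spherical} we may replace $\kappa_j$ by $\kappa_j^{-1}$ on $W_1$. The partial trace over $W_1$ and $W_2$ is then an endomorphism of the simple module $S^n_\pm$. It is a scalar, which we read off at the basis vector $x_{\pm j}^n$. So
\[
\tr(g\,\kappa_j)=d_{j,n}\,\tr\bigl(g\,(\kappa_j^{-1}\otimes p\otimes\kappa_j)\bigr).
\]
The map $g'=g\,(Z_j^{-1}\otimes p\otimes Z_j)$ commutes with $U_{j+1}$. Since $p\kappa_{j+1}=p$, the last trace is $\tr(g'(\kappa_{j+1}^{-1}\otimes\kappa_{j+1}\otimes\kappa_{j+1}))$. Now apply \eqref{eq:spherical} for $U_{j+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Let $\gamma$ be the operator of the braid, and let $\Pi$ be the map $w\mapsto\varepsilon(w)v_\lambda$ on the open strands. Then $J_N=\tr(\gamma\,(\Pi\otimes\kappa))$. Both $v_\lambda$ and $\varepsilon$ involve only the letters $x_1,\dots,x_k$, so $\Pi$ commutes with $U_{k+1}$ and $\Pi\kappa_{k+1}=\Pi$. The operator $Z=\kappa\kappa_{k+1}^{-1}$ also commutes with $U_{k+1}$, and
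\[
J_N=\tr\bigl(\gamma\,(\Pi\otimes Z)\,\kappa_{k+1}\bigr).
\]
On the weight $\epsilon_i$, the operator $Z$ acts as follows:
\begin{equation}\label{eq:Z0}
\begin{array}{c|cc}
 & i\le k & i>k\\ \hline
\text{type }A & q^{N+1-2i} & q^{-k}\\
\text{type }D & q^{2-2i} & q^{1-k-N}
\end{array}
\end{equation}

We treat the cuts $j=k+1,\dots,N_0$ in order. Suppose that $J_N$ has been written as the trace of $\kappa_j$ times a product of weight-preserving $U_j$-maps. Rotate this product so that it starts at a level of the braid which meets $e_j$. Split off the factor $S_{\sigma_j}$ from the copy of $M$ on $e_j$, and decompose according to its degree $n$. Only the diagonal blocks contribute to the trace, and we apply Lemma \ref{lem:onecut} to each of them. This inserts the diagonal operator $\bigoplus_nd_{j,n}\,Z_j^{-1}\otimes p\otimes Z_j$ at that level, and replaces $\kappa_j$ by $\kappa_{j+1}$. All operators in the new product commute with $U_{j+1}$, so we can continue.

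After the last cut, expand the trace in the monomial bases. The projections $p$ select the admissible states, and \eqref{eq:dim} gives \eqref{eq:cut}.

It remains to describe $\theta$ on a state of nonzero amplitude whose monomials lie in $M_{N_0}$. On such a state $\kappa_{N_0+1}$ acts trivially. By \eqref{eq:dim}, \eqref{eq:Z} and \eqref{eq:Z0}, we have $\theta=q^{l_0+Nl_1}$ for linear forms $l_0$ and $l_1$ independent of $N$. This is enough in type $A$. In type $D$ we must show that $l_1$ is twice a linear form. Let $\mu'_j$ and $\mu''_j$ be the $j$th coordinates of the weights of $W_1$ and $W_2$ at cut $j$. This cut contributes $-\mu'_j+\mu''_j-n_j$ to $l_1$. The total weight is the same at all levels, and its $j$th coordinate is $\mu'_j+\sigma_jn_j+\mu''_j$. The operator $Z$ contributes the negative of this number, for each $j>k$. Therefore
\[
l_1=-\sum_j\bigl(2\mu'_j+(1+\sigma_j)n_j\bigr).
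\]
Since $q^{2N}=aq$, this completes the proof.
\end{proof}

\section{Appendix}

We compare our results with two known facts: the dependence on the framing, and the behavior of the colored Homflypt polynomial at roots of unity.

\subsection{The framing factor}
Take the braid with two strands and one negative crossing, with $k=1$ and $\lambda=(r)$. Apply Proposition \ref{prop:cut} with one positive cut, of index $2$, on the closed edge. The admissible states of nonzero amplitude have $x_1^{r-n}x_2^n$ on this edge. By \eqref{eq:doublet} and \eqref{eq:theta}, their amplitudes are $q^{-r^2}\varphi_n\qb rn$. The factor $\varphi_n$ from the crossing cancels the denominator from the cut. With $z=q^{2N-2}$, we obtain
\[
J_N=q^{-r^2}\,b^r\sum_n\qb rn\,(z;q^2)_n\,z^{-n}=q^{-r^2}\,b^rz^{-r},
\]
where $b=q^{N-1}$ in type $A$ and $b=1$ in type $D$. In both types this equals $a^{-r}q^{-r(r-1)}$, which is the value of a negative curl colored by $(r)$.

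\subsection{Kononov and Morozov}
Kononov and Morozov \cite{KM26} describe a factorization of the colored Homflypt polynomial when $q^2$ is a primitive $n$th root of unity. Its basic factor is $P_{(n)}$, which in their examples is the uncolored polynomial at $q=1$, evaluated at $a^n$. Theorem \ref{thm:main} gives the following statement in both theories. Taking $\lambda=\varnothing$ and $\mu=(1)$, we see that it agrees with their observation.

\begin{corollary}
Let $K$ be a knot with framing zero, and let $\zeta^2$ be a primitive $n$th root of unity. For all Young diagrams $\lambda$ and $\mu$, added row by row,
\[
P_{\lambda+n\mu}(K;\zeta,a)=P_\lambda(K;\zeta,a)\,P_\mu(K;\zeta^n,a^n).
\]
\end{corollary}
\begin{proof}
By Theorem \ref{thm:main} we have $P_\lambda=\sum_dG(d)\prod_h\qb{r_h(\lambda)}{d^h}$, where $G$ is a Gaussian and $d^h$ is the part of $d$ on the vertices of height $h$. At $q=\pm1$ the function $G$ is multiplicative and the multinomial coefficients are the ordinary ones, so $\mu\mapsto P_\mu(K;\pm1,a)$ is multiplicative. We may therefore assume that all $r_h(\lambda)<n$.

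In the sum for $P_{\lambda+n\mu}$, write $d=d'+nd''$ with $0\le d'_b<n$. By the $q$-Lucas theorem, the product of the multinomial coefficients vanishes at $q=\zeta$ unless $d'$ is an index in the sum for $\lambda$ and $d''$ is an index in the sum for $\mu$. In that case it is the product of the coefficients for $d'$ at $q=\zeta$ and the ordinary multinomial coefficients for $d''$. Finally, $\zeta^{2n}=1$ and $(-\zeta)^{n^2}=-\zeta^n$, so
\[
G(d;\zeta,a)=G(d';\zeta,a)\,G(d'';\zeta^n,a^n).\qedhere
\]
\end{proof}

\end{document}
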